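# The spectral action at all primes, and reduction of the categorical local Langlands conjecture to connected centre

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the integral spectral action on sheaves on $\mathrm{Bun}_G$ for every reductive group $G$ and every prime $\ell\neq p$, removing a hypothesis of Fargues and Scholze. We then prove that the categorical local Langlands conjecture for groups with connected centre implies it for all quasi-split groups, with rational or integral coefficients. The method is a relative version of Zou's proof of the conjecture for tori.

## 1. Introduction

Let $E$ be a nonarchimedean local field with residue field $\mathbb F_q$ of characteristic $p$, and let $\ell\ne p$. Let $\Lambda$ be an algebraic extension of $\mathbb Q_\ell(\sqrt q)$, or the ring of integers of one. For a connected reductive group $G$ over $E$, put
$$\mathcal D_G=\mathcal D_{\rm lis}(\mathrm{Bun}_G,\Lambda),\qquad X_G=[Z^1(W_E,\hat G)_\Lambda/\hat G].$$
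Call $G$ *good* if $X^*(Z(G))=\pi_1(\hat G)$ has no $\ell$-torsion. Groups with connected centre are good, whereas $\mathrm{SL}_n$ is good only when $\ell\nmid n$.

Fargues and Scholze construct the spectral action $*$ of $\mathrm{Perf}(X_G)$ on $\mathcal D_G$ when $G$ is good or $\Lambda$ is a field [FS, X.0.1]. For quasi-split $G$, a Whittaker datum $(U,\psi)$ over $\Lambda$ gives a sheaf $\mathcal W=i_{1!}\,\text{c-ind}_{U(E)}^{G(E)}\psi$. Their main conjecture [FS, I.10.2], in the form used in [Z1], is the following.

**Conjecture $\mathrm{CL}(G,\psi)$.** There is a $\mathrm{Perf}(X_G)$-linear equivalence $\mathcal D_G^\omega\simeq \mathrm{Coh}^{\rm qc}_{\rm Nilp}(X_G)$ whose ind-extension sends $\mathcal W$ to $\mathcal O$.

Here the right side consists of bounded coherent complexes with quasi-compact support and nilpotent singular support.

### Previous results

- Zou proved the conjecture for tori [Z1]. He later showed that in characteristic zero it passes to quotients by central tori with trivial $H^1$, with partial integral results [Z2].
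- Hansen and Mann proved it for $\mathrm{GL}_n$ over $p$-adic fields with $\Lambda=\overline{\mathbb Q}_\ell$, assuming a compatibility with Eisenstein series [HM, Conjecture 1.6.2].
- Dillery and Eteve extended the spectral action to rigid inner forms. They record the reduction of the conjecture to groups with connected centre as an open problem [DE, §1.1].
- The integral actions in [FS], [Z2] and [DE] all require $G$ to be good. So does the map in [FS] from $\mathcal O(X_G)$ to the integral Bernstein centre.
- The isomorphism $\mathcal O(X_G)\cong\mathrm{End}(\mathcal W)$, called local Langlands in families, is known for $\mathrm{GL}_n$ [He, HeM]. It is also known for symplectic, unitary and odd orthogonal groups away from finitely many primes [DHKM].

### New results

An *enlargement* of $G$ is a group $G'=(G\times T)/\mu$, where $\mu\subset Z(G)$ is finite étale and embedded in a torus $T$. With $D=T/\mu$ we have exact sequences
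$$1\to G\to G'\xrightarrow{d} D\to1,\qquad 1\to\hat D\to\hat G'\to\hat G\to1 .$$
For example, $\mathrm{GL}_n$ is an enlargement of $\mathrm{SL}_n$ if $\operatorname{char}E\nmid n$. Since
$$X^*(Z(G'))=X^*(Z(G))\times_{X^*(\mu)}X^*(T),$$
enlargements of good groups are good.

Every $G$ has an enlargement with connected centre. Let $m$ be the order of $X^*(Z(G))_{\rm tors}$, with its $p$-part removed if $\operatorname{char}E=p$. Embed $\mu=Z(G)[m]$ in an induced torus. Then $X^*(Z(G'))_{\rm tors}=m\cdot X^*(Z(G))_{\rm tors}$. So $Z(G')$ is a torus if $\operatorname{char}E=0$, and is connected but possibly non-reduced otherwise.

**Theorem A.** For every $G$ and every $\ell\neq p$, there is a compactly supported $\Lambda$-linear action of $\mathrm{Perf}(X_G)$ on $\mathcal D_G^\omega$ inducing the Hecke operators, with their Weil group actions and fusion structure. Up to equivalence it does not depend on the choices in its construction. It agrees with the action of [FS] whenever that is defined.

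In particular, $\mathrm{CL}(G,\psi)$ now makes sense at all $\ell\ne p$.

**Theorem B.** Let $G$ be quasi-split and let $G'$ be a good enlargement. Then $\mathrm{CL}(G',\psi)$ implies $\mathrm{CL}(G,\psi)$. Hence, for each $\Lambda$, the conjecture for groups with connected centre implies it for all quasi-split groups.

**Corollary C.** Let $\ell\ne p$ be arbitrary.

1. For every $G$, the action of excursion operators extends to a ring map $\mathcal O(X_G)\to\pi_0\mathrm{End}(\mathrm{id}_{\mathcal D_G})$, and hence to a map to the Bernstein centre of $G(E)$ over $\Lambda$.
2. For every $G$, the coordinate ring of each component of $Z^1(W_E,\hat G)_\Lambda$ has no higher $\hat G$-cohomology. Its ring of invariants commutes with arbitrary base change.
3. If $E$ is $p$-adic, $G=\mathrm{SL}_n$ and $\Lambda=\overline{\mathbb Z}_\ell$, then $\mathcal O(X_G)\to\mathrm{End}(\text{c-ind}_{U(E)}^{G(E)}\psi)$ is an isomorphism.
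4. If $E$ is $p$-adic, $\Lambda=\overline{\mathbb Q}_\ell$, and the hypothesis of Hansen and Mann holds for $\mathrm{GL}_n$, then $\mathrm{CL}(\mathrm{SL}_n,\psi)$ holds for every $\psi$.

Theorem A and parts 1–3 are unconditional. We do not prove the conjecture for groups with connected centre. Section 8 shows that the presentation of $X_G$ used in [FS] can fail when $G$ is not good.

### The idea

In [Z1], Zou shows that $X_D$ is a gerbe over the Cartier dual of $D(E)$. He matches its weight decomposition with the components of $\mathrm{Bun}_D$, and then compares endomorphisms of the Whittaker sheaf. We run this argument over a base: $\mathrm{Bun}_G$ is a fibre of $\mathrm{Bun}_{G'}\to\mathrm{Bun}_D$, while $X_{G'}\to X_G$ is an $X_D$-torsor. The Čech nerve of this torsor consists of the parameter stacks of the good groups $G'\times D^n$.

Enlargements and the lifting of complex parameters are classical; see [La]. A related Fourier duality handles the centre in global geometric Langlands [GRa].

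## 2. Conventions and cited results

Categories are $\infty$-categories. Tensor products and colimits of large categories are formed among presentable $\Lambda$-linear categories. "Continuous" means colimit-preserving. We write $\mathcal D(-)=\mathcal D_{\rm lis}(-,\Lambda)$.

Fix a finite quotient $Q$ of $W_E$ through which it acts on all dual groups under discussion. Let $P$ run over the open subgroups of wild inertia that are normal in $W_E$ and trivial in $Q$. Then $X_G$ is the union of the quasi-compact open and closed substacks $X_G^P$ of cocycles trivial on $P$. Let $e_P\in\mathcal O(X_G)$ be the corresponding idempotent. An action is *compactly supported* if each compact object is fixed by some $e_P$.

Fix a Frobenius element $F$ and a generator $\sigma$ of tame inertia. The discretization $W_P\subset W_E/P$ is an extension of
$$\Gamma_q=\langle F,\sigma\mid F\sigma F^{-1}=\sigma^q\rangle$$
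by a finite $p$-group, and $Z^1(W_E/P,\hat G)=Z^1(W_P,\hat G)$ [FS, VIII.1.3].

Let $C$ be a diagram of compactly generated $\Lambda$-linear categories and continuous functors. Write $\mathcal E=\mathrm{End}(C)$ for the monoidal category of its continuous $\Lambda$-linear natural endomorphisms. Give its mapping complexes the condensed structure $S\mapsto\mathrm{Hom}(\Phi,\Phi'\otimes_\Lambda\Lambda(S))$. They are limits of relatively discrete complexes, hence solid. For $\mathcal D_G$ this is the structure of [FS, IX.1.2].

A *Hecke datum* for $G$ in $\mathcal E$ is a family of exact $\mathrm{Rep}(Q^I)$-linear monoidal functors
$$\mathrm{Rep}_\Lambda((\hat G\rtimes Q)^I)\to\mathcal E^{BW_E^I},$$
functorial in the finite set $I$. The Hecke operators $T_V$ form such a datum in $\mathrm{End}(\mathcal D_G)$ [FS, IX.2.4]. There is a tautological one in $\mathrm{Perf}(X_G)$.

We use the following results of Fargues and Scholze.

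**(F1)** Pullback of solid sheaves has a left adjoint $f_\natural$, satisfying base change and the projection formula. Lisse sheaves are stable under pullback, tensor product, and $f_\natural$ for separated étale $f$. The category $\mathcal D_G$ is compactly generated, and $\mathcal D_{G_1}\otimes\mathcal D_{G_2}\simeq\mathcal D_{G_1\times G_2}$ [FS, VII.3.1, VII.6, VII.7.4, VII.7.10].

**(F2)** Let $G$ be good. Then representations of $\hat G$ generate $\mathrm{Perf}(X_G^P)$ under cones and retracts. Composition with the tautological datum identifies the space of exact $\Lambda$-linear monoidal functors $\mathrm{Perf}(X_G^P)\to\mathcal E$ with the space of Hecke data in $\mathcal E$ on which $P$ acts trivially [FS, VIII.5.1, X.0.1, X.3.1, X.3.4].

The last statement is written in [FS] for the endofunctors of a single category. Its proof applies to any $\mathcal E$ as above. Indeed, it presents $\mathrm{Perf}(X_G^P)$ as a sifted colimit of monoidal categories, indexed by finite sets over $BW_P$, and applies Yoneda's lemma. Restriction of equivariant objects from $W_E/P$ to $W_P$ is fully faithful for our $\mathcal E$ too. For both groups, inertia cohomology with solid $\mathbb Z_\ell$-coefficients is the fibre of $\sigma-1$ on the wild invariants.

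**(F3)** Let $\alpha:G_1\to G_2$ be a map of good groups inducing an isomorphism of adjoint groups. Then $z\in\mathcal O(X_{G_1})$ acts on $\alpha^*A$ through the action on $A$ of its pullback to $X_{G_2}$ [FS, IX.6.1].

We use the following results of Zou.

**(Z1)** For a torus $D$, the stack $X_D$ is a $\hat D^Q$-gerbe over the scheme $\mathrm{Hom}(D(E),\mathbb G_m)$ of smooth characters, naturally in $D$ [Z1, 4.1.4].

**(Z2)** For a torus $D$, acting on $\mathcal W$ gives an equivalence $\mathrm{Perf}^{\rm qc}(X_D)\simeq\mathcal D_D^\omega$. If $K\subset D(E)$ is open and pro-$p$, the structure sheaf of the part over $\mathrm{Hom}(D(E)/K,\mathbb G_m)$ goes to $\Lambda[D(E)/K]$ [Z1, §6.3 and 6.4.1].

**(Z3)** For good quasi-split $G$, the functor $-*\mathcal W$ sends complexes of $Z(\hat G)^Q$-weight $\chi$ to sheaves on the component of $\mathrm{Bun}_G$ with Kottwitz invariant $-\chi$ [Z1, 5.3.3].

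## 3. Functoriality in the group

Let $j\mapsto G_j$ be a diagram of reductive groups indexed by a small category $J$, with all maps inducing isomorphisms of adjoint groups. Pullback makes $j\mapsto\mathcal D_{G_j}$ a contravariant diagram. Let $\mathcal E_j$ be the endomorphism category of its restriction to the undercategory $j/J$. Then $j\mapsto\mathcal E_j$ is covariant.

**Proposition 3.1.** There are Hecke data $h_j$ for $G_j$ in $\mathcal E_j$, natural in $j$, whose component at $j\to k$ is $V\mapsto T_{V|\hat G_k}$.

*Proof.* We carry out the construction of [FS, IX.2] for the whole diagram. As there, we build the kernels over $\mathbb Z_\ell[\sqrt q]$ and extend scalars.

*Step 1: kernels.* Put $\mathrm{Div}^I=(\mathrm{Div}^1)^I$. For $\alpha:j\to k$, let $\mathrm{Hck}_\alpha\to\mathrm{Div}^I$ classify a $G_j$-bundle $\mathcal F$, a $G_k$-bundle $\mathcal F'$, and a modification between $\alpha_*\mathcal F$ and $\mathcal F'$ at the legs. Let $t$ and $s$ be its projections to $\mathrm{Bun}_{G_j}\times\mathrm{Div}^I$ and $\mathrm{Bun}_{G_k}\times\mathrm{Div}^I$.

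Composition of modifications makes $\coprod_\alpha\mathrm{Hck}_\alpha$ a category object in v-stacks. Apply convolution for $(f^*,\otimes,f_\natural)$; see [GR, Ch. 9, §4] for the general construction. This gives an $(\infty,2)$-category $\mathcal K^I$ with the objects of $J$ and
$$\mathrm{Hom}(k,j)=\coprod_{\alpha:j\to k}\mathcal D_\blacksquare(\mathrm{Hck}_\alpha).$$
It acts on the categories $\mathcal D_\blacksquare(\mathrm{Bun}_{G_j}\times\mathrm{Div}^I)$, a kernel $\mathcal S$ acting by $t_\natural(s^*(-)\otimes\mathcal S)$.

The trivial modifications form a subcategory object. The $\natural$-pushforwards $u_\alpha$ of their constant sheaves therefore form a functor $u:J^{\rm op}\to\mathcal K^I$, which acts by the diagram of pullbacks. All of this is functorial in $I$, by base change followed by pushforward along the inclusion that allows additional legs.

*Step 2: Satake kernels.* For a representation $V'$ of $(\hat G_k\rtimes Q)^I$, let $\mathcal S_{V'}$ be its Satake kernel on $\mathrm{Hck}_{\mathrm{id}_k}$. Then $u_\alpha\circ\mathcal S_{V'}$ is its pullback to $\mathrm{Hck}_\alpha$.

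For a representation $V$ of $(\hat G_j\rtimes Q)^I$, we have $\mathcal S_V\circ u_\alpha=a_\natural\mathcal S_V$, where $a:\mathrm{Hck}_{\mathrm{id}_j}\to\mathrm{Hck}_\alpha$ is the natural map. Locally over the target of $t$, the map $a$ is $\mathrm{Gr}^I_{G_j}\to\mathrm{Gr}^I_{G_k}$.

Pushforward along this map preserves Satake categories. It commutes with convolution, fusion and the fibre functors, and induces the dual homomorphism on Tannaka groups [FS, proofs of VI.11.1 and IX.6.1]. The choice of side is immaterial, since the switching automorphism of [FS, VI.12.1] commutes with dual homomorphisms. We obtain isomorphisms
$$\theta_{\alpha,V}:\mathcal S_V\circ u_\alpha\simeq u_\alpha\circ\mathcal S_{V|\hat G_k},$$
induced by the isomorphisms of Satake sheaves which the fibre functor sends to $\mathrm{id}_V$.

*Step 3: coherence.* By Step 2, the kernels $u_\alpha\circ\mathcal S_{V'}$ are closed under composition. Locally on the base they come from relatively perverse sheaves on a Grassmannian, through the fully faithful embedding of [FS, IX.2]. So they have no negative Ext groups [FS, VI.7.2]. The locally full subcategory of $\mathcal K^I$ that they span is thus an ordinary bicategory, and no higher coherences arise.

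It remains to check that the $\theta_{\alpha,V}$ are natural in $V$, and compatible with composition in $\alpha$, tensor products, the action of $\mathrm{Rep}(Q^I)$, and change of $I$. Each condition is induced by an equality of two maps of Satake sheaves. The fibre functor is faithful, so we may check after applying it. Every $\theta$ then becomes an identity, and the conditions hold.

Thus $V\mapsto(\mathcal S_{V|\hat G_k},\theta)$ is a monoidal functor to the endomorphisms of $u|_{j/J}$, naturally in $j$ and $I$.

*Step 4: lisse sheaves.* Let $C$ be a completed algebraic closure of $E$. Pull back along the $W_E^I$-torsor $(\mathrm{Spd}\,C)^I\to\mathrm{Div}^I$. By [FS, IX.1–IX.2], $\mathcal D_{G_k}$ embeds in $\mathcal D_\blacksquare(\mathrm{Bun}_{G_k}\times(\mathrm{Spd}\,C)^I)$ as a full condensed subcategory preserved by Hecke operators. Pullbacks preserve these subcategories too. Restricting to them gives $h_j$. ∎

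**Proposition 3.2.** If all $G_j$ are good, there are monoidal functors $\mathrm{Perf}(X_{G_j})\to\mathcal E_j$, natural in $j$, which induce the family $(h_j)$. The component at $j\to k$ is pullback to $X_{G_k}$ followed by the action of [FS].

*Proof.* By (F3), pullbacks preserve the summands $e_P\mathcal D_{G_k}$. Let $\mathcal E_j^P$ be the endomorphism category of the diagram of all $e_{P'}\mathcal D_{G_k}$, for $j\to k$ and $P'\supset P$. The datum $h_j$ restricts to $\mathcal E_j^P$. There the pro-$p$ group $P$ acts trivially, since it does so on each component.

The equivalence in (F2) is composition with the tautological datum. It is therefore natural in $(G,P)$ and in $\mathcal E$. Taking ends, it identifies natural families of Hecke data with natural families of monoidal functors. We get $\mathrm{Perf}(X_{G_j}^P)\to\mathcal E_j^P$, naturally in $(j,P)$.

Take the limit over $P$. The source becomes $\mathrm{Perf}(X_{G_j})$. The target becomes the full subcategory of $\mathcal E_j$ preserving all the summands $e_P\mathcal D_{G_k}$. The components are as stated by the uniqueness in (F2). ∎

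## 4. Proof of Theorem A

All v-stacks in this section are separated and étale over a stack of bundles for some reductive group.

**Lemma 4.1.** Let $Y\to Z$ be a map of such stacks and let $v:\tilde Z\to Z$ be separated and étale. Then the natural functor
$$\Phi:\mathcal D(Y)\otimes_{\mathcal D(Z)}\mathcal D(\tilde Z)\to\mathcal D(Y\times_Z\tilde Z)$$
is an equivalence.

*Proof.* The adjunction $v_\natural\dashv v^*$ is $\mathcal D(Z)$-linear. The diagonal of $v$ is open and closed, so by base change the identity is a $\mathcal D(Z)$-linear retract of $v^*v_\natural$. Tensoring gives an adjunction $a\dashv b$ between the source of $\Phi$ and $\mathcal D(Y)$, with the identity a retract of $ba$.

Let $w$ be the base change of $v$ to $Y$. Then $\Phi b=w^*$. The mate $w_\natural\Phi\to a$ is an isomorphism, as one checks on pure tensors using (F1). Thus $\Phi$ induces isomorphisms
$$\mathrm{Hom}(x,by)=\mathrm{Hom}(ax,y)=\mathrm{Hom}(\Phi x,\Phi by).$$
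Every object of the source is a retract of some $by$, so $\Phi$ is fully faithful. Every $z$ in the target is a retract of $w^*w_\natural z=\Phi b\,w_\natural z$, so $\Phi$ is essentially surjective. ∎

Let $G'$ be an enlargement of $G$. Let $G^n=G'\times D^n$ be the cosimplicial group given by the cobar construction of $G'\to D\leftarrow1$. Its cofaces insert $d(g)$, repeat a coordinate, or append $1$. It is coaugmented by $G^{-1}=G$. All its maps induce isomorphisms of adjoint groups.

Fix an open pro-$p$ subgroup $K\subset T(E)$ with $K\cap\mu(E)=1$. Since $T\to D$ is étale, $K$ is also an open subgroup of $D(E)$. The maps from $BK$ to $\mathrm{Bun}_T$ and to $\mathrm{Bun}_D$ are separated and étale.

**Proposition 4.2.** Pullback gives equivalences
$$\operatorname*{colim}_{[n]\in\Delta^{\rm op}}\mathcal D_{G^n}\simeq\mathcal D_{G'}\otimes_{\mathcal D_D}\mathrm{Mod}_\Lambda\simeq\mathcal D_G .$$

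*Proof.* By the Künneth formula in (F1), $\mathcal D_{G^\bullet}$ is the bar construction computing the middle term.

A $G$-bundle is a $G'$-bundle with a trivialization of the induced $D$-bundle. So $\mathrm{Bun}_G=\mathrm{Bun}_{G'}\times_{\mathrm{Bun}_D}*$. The homomorphism $G\times T\to G'$ then induces an isomorphism over $BK$,
$$\mathrm{Bun}_G\times BK\simeq\mathrm{Bun}_{G'}\times_{\mathrm{Bun}_D}BK,\tag{4.1}$$
as one checks after pullback along the cover $*\to BK$. Applying Lemma 4.1 twice gives $\mathcal D(BK)$-linear equivalences
$$\mathcal D_{G'}\otimes_{\mathcal D_D}\mathcal D(BK)\simeq\mathcal D(\mathrm{Bun}_G\times BK)\simeq\mathcal D_{G\times T}\otimes_{\mathcal D_T}\mathcal D(BK)\simeq\mathcal D_G\otimes\mathcal D(BK).\tag{4.2}$$
Now tensor along $\mathcal D(BK)\to\mathrm{Mod}_\Lambda$. ∎

*Proof of Theorem A.* Choose $G'$ good, so that $G^n$ is good for all $n\geq0$. Apply Proposition 3.1 to the coaugmented diagram. By Proposition 4.2,
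$$\mathcal E_{-1}\simeq\mathrm{End}\big((\mathcal D_{G^n})_{n\ge0}\big)\simeq\lim_{[n]\in\Delta}\mathcal E_n .$$
The second equivalence holds because a category is the colimit of its undercategories. Proposition 3.2 now gives monoidal functors
$$\mathrm{Perf}(X_G)\to\lim_{\Delta}\mathrm{Perf}(X_{G^n})\to\lim_\Delta\mathcal E_n\simeq\mathcal E_{-1}\to\mathrm{End}(\mathcal D_G).\tag{4.3}$$
This is the action. By construction, pullback along each $G^m\to G^n$ is $\mathrm{Perf}(X_{G^m})$-linear, compatibly with composition, for all $m,n\geq-1$.

*Hecke operators.* The tautological datum on $X_G$ pulls back to the restriction of the tautological datum on $X_{G^n}$. Its image in $\mathcal E_n$ is thus $h_n$ restricted to representations of $(\hat G\rtimes Q)^I$, naturally in $n$. By Proposition 3.1 this family is the image of $h_{-1}$. Hence (4.3) induces the Hecke datum of $G$.

*Compact objects.* Perfect complexes are dualizable. They therefore act by functors with continuous right adjoints, which preserve compact objects.

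*Compact support.* By linearity, $e_P$ acts as the identity on pullbacks of objects of $e_P\mathcal D_{G'}$. As $P$ varies these generate $\mathcal D_G$, by Proposition 4.2. So $A=\operatorname{colim}_Pe_PA$ for every $A$, and a compact $A$ equals some $e_PA$.

*Agreement with [FS].* In the cases covered by [FS, X.0.1], a compactly supported action is determined by its Hecke datum.

*Independence of choices.* Given two good enlargements $G_1',G_2'$, form the bicosimplicial group
$$G^{m,n}=\big((G\times T_1\times T_2)/(\mu_1\times\mu_2)\big)\times D_1^m\times D_2^n ,$$
coaugmented by $G^{m,-1}=G_1^m$ and $G^{-1,n}=G_2^n$. These groups are good for $(m,n)\ne(-1,-1)$. As in (4.3), $\mathrm{Perf}(X_G)$ acts on their whole diagram of categories. We get linear functors
$$\operatorname{colim}\mathcal D_{G_1^\bullet}\leftarrow\operatorname{colim}\mathcal D_{G^{\bullet,\bullet}}\to\operatorname{colim}\mathcal D_{G_2^\bullet}$$
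over $\mathcal D_G$. They are equivalences by Proposition 4.2, applied to rows and to columns. ∎

## 5. The spectral side of an enlargement

From now on $G'$ is a good enlargement, $K$ is as above, and $X=X_G$.

By (Z1), the central torus $T\subset G'$ gives a map $X_{G'}\to\mathrm{Hom}(T(E),\mathbb G_m)$. Let $Y=[Z'_K/\hat G']$ be the open and closed substack where this character is trivial on $K$. Define $Y_D=[N/\hat D]\subset X_D$ in the same way, using $K\subset D(E)$. Let $\pi:Y\to X$ be the projection.

**Lemma 5.1.** The group $N$ is diagonalizable of finite type, and $Z'_K\to Z^1(W_E,\hat G)$ is an $N$-torsor.

*Proof.* By (Z1), $N$ is an extension of $\mathrm{Hom}(D(E)/K,\mathbb G_m)$ by $\hat D/\hat D^Q$. So it is flat and quasi-compact. It is therefore a flat closed subgroup of some $Z^1(W_P,\hat D)\subset\hat D^r$, hence diagonalizable.

Two lifts of a cocycle to $Z'_K$ differ by a unique point of $N$. It remains to lift a cocycle $\varphi:W_P\to\hat G(A)$ after a faithfully flat extension of $A$. We may assume that its values on generators lift to $\hat G'(A)$. By [Z1, 4.1.1] we may also assume that $A^\times$ is divisible. The obstruction to lifting to a $\hat G'$-cocycle lies in $H^2(W_P,M)$, where $M=X_*(\hat D)\otimes A^\times$.

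We first show that this group is killed by a power of $p$. Let $M'$ be a divisible module on which $\Gamma_q$ acts through a finite quotient. The Fox derivatives of the defining relation show that $H^2(\Gamma_q,M')$ embeds in
$$M'/\big((1-\sigma^q)M'+(F-1-\sigma-\dots-\sigma^{q-1})M'\big).$$
The order of $\sigma$ on $M'$ is prime to $p$, so this is the cokernel of $F-q$ on $M'/(1-\sigma)M'$. If $F^r=1$ on $M'$, then $F-q$ divides the surjective operator $1-q^r$. Thus $H^2(\Gamma_q,M')=0$.

Let $\bar P$ be the finite $p$-group $\ker(W_P\to\Gamma_q)$. Take for $M'$ the image of the $\bar P$-norm on $M$. Both $M^{\bar P}/M'$ and $H^{>0}(\bar P,M)$ are killed by $|\bar P|$. The Hochschild–Serre spectral sequence proves the claim.

Since $M$ is divisible, the obstruction therefore comes from $H^2(W_P,M[p^\infty])$. The module $M[p^\infty]$ is a direct sum of copies of $M_0=X_*(\hat D)\otimes\mathbb Q_p/\mathbb Z_p$. Cohomology of $W_P$ commutes with filtered colimits, as $W_P$ is of type $FP_\infty$. On finite $p$-primary modules, tame inertia and its discretization $\mathbb Z[1/p]$ have the same invariants and no higher cohomology. Hence
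$$\operatorname{colim}_PH^2(W_P,M_0)=H^2(\mathrm{Gal}_E,M_0).$$
If $E$ is $p$-adic, the right side is Tate dual to $(X^*(\hat D)\otimes\mathbb Z_p(1))^{\mathrm{Gal}_E}=0$. If $\operatorname{char}E=p$, it vanishes because $\mathrm{cd}_p\,\mathrm{Gal}_E\le1$. So $\varphi$ lifts after shrinking $P$.

The lift defines a character $K\to A^\times$. By divisibility it extends to $D(E)$. By (Z1) the extension comes locally from a $\hat D$-cocycle. Twisting by the inverse of that cocycle moves the lift into $Z'_K$. ∎

In particular $\pi$ is faithfully flat and quasi-compact. Write $\mathcal P(-)=\mathrm{Ind}\,\mathrm{Perf}^{\rm qc}(-)$. Compactly supported actions extend to these categories. Pullback $\pi^*:\mathcal P(X)\to\mathcal P(Y)$ preserves compact objects. Its right adjoint $\pi_*$ is thus continuous, and satisfies the projection formula. Let $\mathrm{pr}_1,\mathrm{pr}_2:Y\times_XY\to Y$ be the projections.

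**Lemma 5.2.**

1. We have $\pi_*\mathcal O=\bigoplus_\chi L_\chi$ in $\mathcal P(X)$, for line bundles $L_\chi$ with $L_0=\mathcal O$. For $\mathcal F,\mathcal G\in\mathrm{Coh}^{\rm qc}(X)$,
$$\mathrm{Hom}(\pi^*\mathcal F,\pi^*\mathcal G)=\bigoplus_\chi\mathrm{Hom}(\mathcal F,L_\chi\otimes\mathcal G).\tag{5.1}$$
2. The base change map $\pi^*\pi_*\to\mathrm{pr}_{1*}\mathrm{pr}_2^*$ is an isomorphism on $\mathcal P(Y)$.
3. A quasi-coherent complex $\mathcal F$ on $X$ lies in $\mathrm{Coh}^{\rm qc}_{\rm Nilp}(X)$ if and only if $\pi^*\mathcal F$ lies in $\mathrm{Coh}^{\rm qc}_{\rm Nilp}(Y)$.

*Proof.* By Lemma 5.1, the structure sheaf of $Z'_K$ is a direct sum of line bundles $\mathcal O_\chi$ on $Z^1(W_E,\hat G)$, indexed by $\chi\in X^*(N)$. They are $\hat G'$-equivariant, because $\hat D$ is central. So a representation $V$ of $\hat G'$, viewed as a bundle on $Y$, has quasi-coherent pushforward
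$$\bigoplus_\chi(V\otimes\mathcal O_\chi)^{\hat D},$$
a direct sum of vector bundles. For trivial $V$ the nonzero summands are the $L_\chi$.

Maps out of an object of $\mathrm{Coh}^{\rm qc}$ commute with uniformly bounded-below direct sums. This proves (5.1). It also shows that the same direct sum computes $\pi_*V$ in $\mathcal P(X)$, and likewise for $\mathrm{pr}_{1*}\mathrm{pr}_2^*V$. Flat base change then proves part 2 for these $V$. They generate $\mathcal P(Y)$ by (F2).

In part 3, boundedness, coherence and quasi-compactness of support follow from faithfully flat descent. For singular support, let $R$ be the coordinate ring of a component of $Z^1(W_E,\hat G)$, and $R'$ that of its preimage. Then $R\to R'$ is faithfully flat and syntomic. The singular support of a coherent complex $M$ is the support of $\mathrm{Ext}_R^*(M,M)$ over $\mathrm{Sym}\,H^1(\mathbb L_{R/\Lambda}^\vee)$, which acts through the Atiyah class [FS, VIII.2.2].

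We have $\mathrm{Ext}^*_{R'}(M_{R'},M_{R'})=\mathrm{Ext}_R^*(M,M)\otimes_RR'$. By functoriality of the Atiyah class, the action on this module factors through the surjection
$$H^1(\mathbb L_{R'/\Lambda}^\vee)\to H^1(\mathbb L_{R/\Lambda}^\vee)\otimes_RR'.$$
So the singular support of $M_{R'}$ is the pullback of that of $M$, embedded through $\hat{\mathfrak g}^*\subset\hat{\mathfrak g}'^*$. A vector is nilpotent when its orbit closure contains $0$. Since $\hat G'$ acts on $\hat{\mathfrak g}^*$ through $\hat G$, the two nilpotence conditions agree. ∎

## 6. Base change

A pro-$p$ subgroup of $Z(H)(E)$, for $H$ reductive, acts on the identity functor of $\mathcal D_H$. Averaging cuts out the direct summand on which it acts trivially.

**Lemma 6.1.** Let $H$ be good, $S\subset H$ a central torus, and $K_S\subset S(E)$ open and pro-$p$. The idempotent of $\mathcal O(X_H)$ defined by $\mathrm{Hom}(S(E)/K_S,\mathbb G_m)$ acts as the projector onto the $K_S$-trivial summand.

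*Proof.* Both are central idempotents of $\mathcal D_H$. This category is generated by sheaves on single strata, so it suffices to compare them in the Bernstein centre of each $H_b(E)$. There it suffices to compare them on irreducible $\overline{\mathbb Q}_\ell$-representations. They agree by compatibility with central characters [FS, IX.0.5(iii)] and the description of parameters on strata [FS, IX.7.2]. The twist in that description lies in the derived group of $\hat H$, so it disappears in $\hat S$. ∎

Identify $(G\times T\times T)/\mu^2$ with $G^1=G'\times D$ by
$$[g,t_1,t_2]\mapsto([g,t_1t_2],\bar t_2).$$
The two cofaces $G'\to G^1$ become $\iota_1[g,t]=[g,t,1]$ and $\iota_2[g,t]=[g,1,t]$. They are dual to the projections of $X_{G^1}=X_{G'}\times_XX_{G'}$.

Let $\mathcal C_0\subset\mathcal D_{G'}$ be the $K$-trivial summand, and $\mathcal C_1\subset\mathcal D_{G^1}$ the $K^2$-trivial summand. By Lemma 6.1 these are the summands over $Y$ and over $Y\times_XY\simeq Y\times Y_D$. Pullback gives
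$$\mathrm{res}:\mathcal C_0\to\mathcal D_G,\qquad \mathrm{res}_i=\iota_i^*:\mathcal C_1\to\mathcal C_0 .$$

**Lemma 6.2.** These functors have left adjoints $\mathrm{ind}$ and $\mathrm{ind}_i$. The identity is a retract of $\mathrm{res}\circ\mathrm{ind}$. The base change map $\mathrm{ind}\circ\mathrm{res}\to\mathrm{res}_1\circ\mathrm{ind}_2$ is an isomorphism.

*Proof.* Base change $\mathrm{Bun}_{G^1}\to\mathrm{Bun}_D^2$ along $BK\to\mathrm{Bun}_D$ in either factor or both. By (4.1) this gives a cartesian square of separated étale maps
$$\begin{array}{ccc}\mathrm{Bun}_G\times BK^2&\to&\mathrm{Bun}_{G'}\times BK\\ \downarrow&&\downarrow\\ BK\times\mathrm{Bun}_{G'}&\to&\mathrm{Bun}_{G^1}.\end{array}$$
The group $K^2$ acts compatibly on the identity maps of all four stacks. So pullbacks and $\natural$-pushforwards commute with projection to the $K^2$-trivial summands. By (4.2), these summands are $\mathcal D_G,\mathcal C_0,\mathcal C_0,\mathcal C_1$, and the pullbacks are the restriction functors.

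The adjoints and base change now follow from (F1). The retraction comes from the open and closed diagonal, as in Lemma 4.1. ∎

Explicitly, $\mathrm{ind}\,A$ is the $\natural$-pushforward of $A\boxtimes\Lambda$ along $\mathrm{Bun}_G\times BK\to\mathrm{Bun}_{G'}$. The functor $\mathrm{ind}$ is conservative and preserves compact objects.

The restriction functors are compatibly linear, by §4. Perfect complexes are dualizable, so the left adjoints are linear as well. Thus $\mathrm{ind}$ is linear along $\pi^*$, and $\mathrm{ind}_i$ is linear along $\mathrm{pr}_i^*$.

**Proposition 6.3.** For $M\in\mathcal P(Y)$ and $A\in\mathcal D_G$, the map
$$\gamma:\pi_*M*A\to\mathrm{res}(M*\mathrm{ind}\,A)$$
induced by the counit $\pi^*\pi_*M\to M$ is an isomorphism. In particular, $\mathrm{res}\,\mathrm{ind}\,A\simeq\bigoplus_\chi L_\chi*A$.

*Proof.* First consider the analogous map one level higher:
$$\gamma_1:\mathrm{pr}_{1*}M_1*A'\to\mathrm{res}_1(M_1*\mathrm{ind}_1A'),\qquad M_1\in\mathcal P(Y\times Y_D),\ A'\in\mathcal C_0.$$
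In the coordinates $G'\times D$, the map $\iota_1$ is $g\mapsto(g,1)$. Put $\mathcal W_K=\Lambda[D(E)/K]$. Then $\mathrm{ind}_1A'=A'\boxtimes\mathcal W_K$ and $\mathrm{res}_1=\mathrm{id}\otimes\mathrm{Hom}(\mathcal W_K,-)$. Hecke operators for $D$ act through the second factor of $\mathcal D_{G'}\otimes\mathcal D_D$. By (F2), so does $\mathrm{Perf}(X_D)$.

Both sides of $\gamma_1$ are continuous and $\mathcal P(Y)$-linear in $M_1$. By (F2) we may therefore assume that $M_1$ is pulled back from a line bundle $M_2$ on $Y_D$. Then $\gamma_1$ is $A'$ tensored with
$$\mathrm{Hom}(\mathcal O_{Y_D},M_2)\to\mathrm{Hom}(\mathcal W_K,M_2*\mathcal W_K).$$
This is an isomorphism by Zou's theorem (Z2).

Now use $\mathrm{ind}_1\mathrm{ind}=\mathrm{ind}_2\mathrm{ind}$ to form the square
$$\begin{array}{ccc}\pi^*\pi_*M*\mathrm{ind}\,A&\xrightarrow{\ \mathrm{ind}(\gamma)\ }&\mathrm{ind}\,\mathrm{res}(M*\mathrm{ind}\,A)\\ \downarrow&&\downarrow\\ \mathrm{pr}_{1*}\mathrm{pr}_2^*M*\mathrm{ind}\,A&\xrightarrow{\ \gamma_1\ }&\mathrm{res}_1\mathrm{ind}_2(M*\mathrm{ind}\,A).\end{array}$$
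It commutes: under $\mathrm{ind}_1\dashv\mathrm{res}_1$, both composites correspond to $\mathrm{ind}_2$ applied to the counit map $\pi^*\pi_*M*\mathrm{ind}\,A\to M*\mathrm{ind}\,A$. The vertical maps are isomorphisms by Lemmas 5.2 and 6.2. Hence $\mathrm{ind}(\gamma)$ is an isomorphism, and so is $\gamma$. ∎

## 7. Proofs of Theorem B and Corollary C

Suppose $G$ is quasi-split. The datum $(U,\psi)$ is also a Whittaker datum for $G'$; let $\mathcal W'$ be its sheaf. Since $G(E)\times K$ is an open subgroup of $G'(E)$, induction in stages gives
$$\mathrm{ind}\,\mathcal W=i_{1!}\,\text{c-ind}_{U(E)\times K}^{G'(E)}(\psi\boxtimes1).$$
This is the summand of $\mathcal W'$ in $\mathcal C_0$.

*Proof of Theorem B.* Assume $\mathrm{CL}(G',\psi)$. By linearity it restricts to an equivalence
$$\mathbf L':\mathcal C_0\simeq\mathrm{Ind}\,\mathrm{Coh}^{\rm qc}_{\rm Nilp}(Y),\qquad \mathbf L'(\mathrm{ind}\,\mathcal W)=\mathcal O .$$

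*Step 1: the functor.* The object $\mathrm{ind}(e_P\mathcal W)$ is compact, because $\pi^{-1}(X^P)$ is quasi-compact. For any $A$, the functor $\mathrm{Hom}(A,-)$ is a retract of $\mathrm{Hom}(\mathrm{ind}\,A,\mathrm{ind}(-))$. So $e_P\mathcal W$ is compact too.

The right adjoints
$$c:\mathcal D_G\to\mathcal P(X),\qquad c':\mathcal C_0\to\mathcal P(Y)$$
of $-*\mathcal W$ and $-*\mathrm{ind}\,\mathcal W$ are therefore continuous and linear. By adjunction $c\circ\mathrm{res}=\pi_*c'$. Let $\beta:\pi^*c\to c'\circ\mathrm{ind}$ be the mate. For $M\in\mathrm{Perf}^{\rm qc}(Y)$, the map $\pi_*(M\otimes\beta_A)$ is
$$\pi_*M\otimes cA=c(\pi_*M*A)\xrightarrow{c(\gamma)}c\,\mathrm{res}(M*\mathrm{ind}\,A)=\pi_*(M\otimes c'\,\mathrm{ind}\,A).$$
It is an isomorphism by Proposition 6.3. The functors $\pi_*(M\otimes-)$ are jointly conservative, so $\beta$ is an isomorphism.

Let $\rho:\mathcal P\to\mathrm{QCoh}$ be the continuous extension of the inclusion. Put $\mathbf L=\rho c$ on $\mathcal D_G^\omega$.

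For compact $A'$, the object $c'A'$ represents $\mathrm{Hom}(-,\mathbf L'A')$ on perfect complexes. We claim that $\rho c'A'\to\mathbf L'A'$ is an isomorphism. Work on one component $[\mathrm{Spec}\,R/\hat G']$, and write $\mathcal O(\hat G')$ as a filtered colimit of finite projective representations $V_i$. On bounded-below complexes, $\operatorname{colim}_i\mathrm{Hom}(V_i^\vee,-)$ computes the underlying $R$-module. By continuity, on $\mathcal P$ it computes the underlying module of $\rho(-)$. This proves the claim.

We obtain a $\mathrm{Perf}(X)$-linear isomorphism
$$\pi^*\mathbf LA\simeq\mathbf L'(\mathrm{ind}\,A),\qquad A\in\mathcal D_G^\omega.\tag{7.1}$$
By Lemma 5.2(3), $\mathbf L$ takes values in $\mathrm{Coh}^{\rm qc}_{\rm Nilp}(X)$. The units $e_P\mathcal O\to\mathbf L(e_P\mathcal W)$ are isomorphisms, since they become so after applying $\pi^*$. Thus the ind-extension of $\mathbf L$ sends $\mathcal W$ to $\mathcal O$.

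*Step 2: full faithfulness.* For compact $A,B$, consider
$$\begin{array}{ccc}\bigoplus_\chi\mathrm{Hom}(A,L_\chi*B)&\xrightarrow{\ \mathbf L\ }&\bigoplus_\chi\mathrm{Hom}(\mathbf LA,L_\chi\otimes\mathbf LB)\\ \downarrow&&\downarrow\\ \mathrm{Hom}(\mathrm{ind}\,A,\mathrm{ind}\,B)&\xrightarrow{\ \mathbf L'\ }&\mathrm{Hom}(\pi^*\mathbf LA,\pi^*\mathbf LB).\end{array}$$
The vertical maps apply $\mathrm{ind}$ or $\pi^*$ and then the counits $\pi^*L_\chi\to\mathcal O$. The square commutes because (7.1) is linear.

The vertical maps are isomorphisms by Proposition 6.3 and (5.1). The bottom map is one by assumption. So the top map is an isomorphism on each summand. The summand $\chi=0$ gives full faithfulness.

*Step 3: essential surjectivity.* Let $\mathcal G\in\mathrm{Ind}\,\mathrm{Coh}^{\rm qc}_{\rm Nilp}(X)$ satisfy $\mathrm{Hom}(\mathbf LA,\mathcal G)=0$ for all compact $A$. It suffices to show that $\mathcal G=0$.

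By Lemma 5.2(3) we may write $\pi^*\mathcal G=\mathbf L'A'$. Formula (5.1) extends to ind-objects $\mathcal G$, so
$$\mathrm{Hom}(A,\mathrm{res}\,A')=\mathrm{Hom}(\pi^*\mathbf LA,\pi^*\mathcal G)=\bigoplus_\chi\mathrm{Hom}(\mathbf L(L_\chi^{-1}*A),\mathcal G)=0 .$$
Hence $\mathrm{res}\,A'=0$. Now $\mathrm{Bun}_G$ surjects onto the part of $\mathrm{Bun}_{G'}$ over the neutral component of $\mathrm{Bun}_D$. So $A'$ vanishes on that part. It is thus a filtered colimit of compact objects $A'_i\in\mathcal C_0$ supported on the other components.

By (Z3), $\mathrm{Hom}(M,\mathbf L'A'_i)=0$ for every $M\in\mathrm{Perf}^{\rm qc}(Y)$ of $\hat D^Q$-weight zero. Perfect complexes detect nonzero coherent complexes, as seen in Step 1. So each $\mathbf L'A_i'$ has no weight zero part, and neither does $\mathbf L'A'$.

But $\pi^*\mathcal G$ has pure weight zero. Therefore $\pi^*\mathcal G=0$, and (5.1) gives $\mathcal G=0$. ∎

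*Proof of Corollary C.*

(1) Take endomorphisms of the unit in Theorem A. Excursion operators are computed from the Hecke datum, and on the tautological datum they give the corresponding invariant functions [Z1, proof of 5.2.1].

(2) By Lemma 5.1, the coordinate ring of a component is a $\hat G'$-equivariant direct summand of that of its preimage in $Z'_K$. This preimage is a finite union of components of $Z^1(W_E,\hat G')$. Both assertions hold for the good group $G'$ [FS, VIII.0.2], and both pass to direct summands. Since $\hat D$ is diagonalizable, a $\hat G$-module has the same cohomology for $\hat G$ and $\hat G'$.

(3) Take $G'=\mathrm{GL}_n$. By [He, HeM] there is an isomorphism $\mathcal O(X_{G'})\cong\mathrm{End}(\mathcal W')$ interpolating the local Langlands correspondence. By [FS, IX.7.4] it is the map given by the spectral action. Cutting by idempotents gives
$$\mathcal O(\pi^{-1}X^P)\cong\mathrm{End}(\mathrm{ind}\,e_P\mathcal W).$$
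By Proposition 6.3, this is the map induced on $H^0$ by
$$\mathrm{Hom}(e_P\mathcal O,\pi_*\mathcal O)\to\mathrm{Hom}(e_P\mathcal W,\pi_*\mathcal O*\mathcal W).$$
Its direct summand for $L_0$ is $\mathcal O(X^P)\to\mathrm{End}(e_P\mathcal W)$, which is therefore an isomorphism. Take the limit over $P$.

(4) Apply Theorem B to the theorem of [HM]. All Whittaker data of $\mathrm{GL}_n$ are conjugate, so every $\psi$ is covered. ∎

## 8. Excursion operators do not suffice at bad primes

For good $G$, the excursion algebra equals $\mathcal O(X_G^P)$ [FS, VIII.3.6]. This is the presentation behind (F2), read on endomorphisms of the unit. It fails in general.

**Proposition 8.1.** Let $G=\mathrm{SL}_2$, $\ell=2$, $q\equiv3\pmod4$, and let $\Lambda$ be a ring of integers. Then some invariant function on the scheme of tame parameters is not in the image of the excursion algebra.

*Proof.* Given $\varphi:\Gamma_q\to\mathrm{PGL}_2$, locally choose lifts $\tilde F,\tilde\sigma\in\mathrm{SL}_2$ of its values on the generators. Put
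$$\varepsilon(\varphi)=\tilde F\tilde\sigma\tilde F^{-1}\tilde\sigma^{-q}\in\mu_2 .$$
Since $q$ is odd, this does not depend on the lifts. So $\varepsilon$ is an invariant function.

Let $\varphi_0$ be trivial, and let $\varphi_1(F)=1$ and $\varphi_1(\sigma)=\mathrm{diag}(-1,1)$. Then $\varepsilon(\varphi_0)=1$ and $\varepsilon(\varphi_1)=(-1)^{(q-1)/2}=-1$.

An excursion function has the form $\varphi\mapsto f(\varphi(\gamma_1),\dots,\varphi(\gamma_r))$, with $f$ an invariant function on $\mathrm{PGL}_2^r$. Write $\varphi_1(\gamma_i)=\mathrm{diag}(-1,1)^{a_i}$. The Laurent polynomial
$$f\big(\mathrm{diag}(t,1)^{a_1},\dots,\mathrm{diag}(t,1)^{a_r}\big)$$
is invariant under $t\mapsto t^{-1}$, so it lies in $\Lambda[t+t^{-1}]$. Its values at $t=1$ and $t=-1$ are therefore congruent modulo $4$. These are the values of the excursion function at $\varphi_0$ and $\varphi_1$. The two values of $\varepsilon$ are not congruent modulo $4$. ∎
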